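\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\step}[2]{\par\medskip\noindent\underline{\textsc{Step} #1}: \textit{#2}\par\nopagebreak\smallskip}

\begin{document}
\allowdisplaybreaks

\title[Breathers and edges]{Absence of localized breathers and global attraction for Klein--Gordon equations with an edge in the nonlinear medium}
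\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nonlinear Klein--Gordon equation
$$
\partial_{tt}U-\Delta U+m^2U=\one_\Omega(x)F(U)\quad\text{on }\R\times\R^N,\quad N\in\{2,3\},
$$
has no finite-energy breather of any amplitude or period if $F$ is a cubic polynomial with $F(0)=0$ and $\Omega$ is a rectangle or a box. Moreover, every solution that is bounded in the energy space converges locally to the set of stationary solutions. The same holds for every bounded medium with one exposed edge whose angle avoids an explicit discrete set. No smallness, symmetry or Fermi golden rule is assumed.
\end{abstract}

\maketitle

\section{Introduction}

A breather of a nonlinear wave equation is a real-valued solution that is periodic and nonconstant in time and decays at spatial infinity. As in~\cite{MS}, we call it strongly localized if it is square integrable in space. In one space dimension the sine-Gordon equation has an explicit family of such solutions, which most perturbations destroy~\cite{Den}. Others have been constructed for specially chosen periodic coefficients~\cite{BCLS,HiR}. For the nonexistence of small breathers we refer to~\cite{KMM,GGSZ}.

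\medskip

In dimensions $N\ge2$, weakly localized breathers were found by Scheider~\cite{Sch} and by Mandel and Scheider~\cite{MS}. The latter paper provides unbounded sequences of them for
\begin{equation}\label{eq:MS}
\partial_{tt}U-\Delta U+m^2U=Q(x)|U|^{p-2}U
\end{equation}
with localized $Q$. Its authors expect such solutions to decay only like $|x|^{(1-N)/2}$, and they leave open whether strongly localized breathers exist for $N\ge 2$. The question is a basic one for the long-time dynamics. A strongly localized breather would contradict the global attraction to stationary states, which is conjectured for generic equations without symmetry; see the survey by Komech and Kopylova~\cite{KKo}.

If the frequency exceeds the mass, all nonconstant Fourier modes solve Helmholtz equations, and linear arguments exclude localization. For constant coefficients this goes back to Coron~\cite{Cor} and Pyke, Sigal~\cite{PS}. Much stronger rigidity results are now available for the massless quintic equation~\cite{CHS}. The difficult case is that of frequencies below the mass. Here some modes decay exponentially, and one has to show that the nonlinearity forces one of the others to radiate. For small solutions this follows from a Fermi golden rule, which is imposed as a hypothesis~\cite{Sig,SW,BC}. Without smallness, there are results for solutions of a special form~\cite{Man} or with bounded time spectrum~\cite{Com}. Global attraction is known for interactions of finite rank, such as point or mean field nonlinearities~\cite{KK1,KK2,KKo}. Apart from repulsive cases covered by virial identities, we know of no such result for an explicit Klein--Gordon equation in dimension $N\geq 2$ whose nonlinearity acts locally on an open set.

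\medskip

In this paper we settle both questions for a class of explicit equations that includes~\eqref{eq:MS} with $p=4$ and $Q$ the characteristic function of a square or a cube. We consider real-valued solutions of
\begin{equation}\label{eq:KG}
\partial_{tt}U-\Delta U+m^2U=f(x,U),\qquad f(x,U)=\sum_{j=1}^d q_j(x)U^j,
\end{equation}
where $x\in\R^N$ and $m>0$. Given an angle $\theta\in(0,2\pi)\setminus\{\pi\}$, we put
$$
S:=\{(r\cos\varphi,r\sin\varphi): r>0,\ 0<\varphi<\theta\}.
$$
We use coordinates $(y,z)\in\R^2\times\R^{N-2}$, so that $z$ is absent if $N=2$. Our assumptions are the following.
\begin{itemize}
\item[(A1)] Either $N=2$ and $d\ge2$, or $N=3$ and $d\in\{2,3\}$. The functions $q_j\in L^\infty(\R^N)$ are real and compactly supported. We write $\cD$ for the unbounded component of the complement of their supports.
\item[(A2)] There is a smooth diffeomorphism $\Phi$ from a neighbourhood of the origin onto an open subset of $\R^N$ such that $\Phi'(0,z)$ is orthogonal for all $z$, $\Phi(y,z)\in\cD$ whenever $y\notin\overline S$, and
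$$
q_j(\Phi(y,z))=\one_S(y)\,\tilde q_j(y,z)\quad\text{with smooth }\tilde q_j\text{ and }\tilde q_d(0,0)\neq0.
$$
\item[(A3)] Either $d=3$ and $\theta=\frac\pi2$, or there is no integer $n\ge1$ for which the two equations
\begin{equation}\label{eq:angle}
\int_0^\theta\big(ae^{in\varphi}+be^{-in\varphi}\big)^d\,e^{\pm i(dn+2)\varphi}\dd\varphi=0
\end{equation}
have a common solution $(a,b)\in\C^2\setminus\{0\}$.
\end{itemize}

Assumption (A2) says that the outer boundary of the medium has a corner ($N=2$) or a possibly curved piece of edge ($N=3$) with opening angle $\theta$. It is a local condition. Elsewhere the coefficients may be rough and of either sign, and $q_1$ may create any number of bound states. The angles excluded by (A3) form a discrete set and have algebraic cosines, see Lemma~\ref{lem:angles}. The right angle is listed separately because~\eqref{eq:angle} does have a solution for $d=3$, $\theta=\frac\pi2$, $n=1$, so that an additional argument is needed.

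By a \emph{solution} on a time interval $J$ we mean a distributional solution with $U\in L^\infty(J;H^1(B))$ and $\partial_tU\in L^\infty(J;L^2(B))$ for every ball $B$. We denote by $B_R$ the ball of radius $R$ about the origin, and by $\mathcal S$ the set of stationary solutions in $H^1(\R^N)$.

\begin{thm}\label{thm:main}
Assume (A1)--(A3).
\begin{itemize}
\item[(i)] If $U$ is a $T$-periodic solution of~\eqref{eq:KG} that is not constant in time, then
\begin{equation}\label{eq:tail}
\liminf_{R\to\infty}\frac1R\int_0^T\!\!\int_{B_R}|U|^2\dd x\dd t>0.
\end{equation}
In particular, \eqref{eq:KG} has no strongly localized breather.
\item[(ii)] Let $U$ be a solution on $[0,\infty)$ such that $(U,\partial_tU)$ is continuous and bounded in $H^1(\R^N)\times L^2(\R^N)$. Then every sequence $t_n\to\infty$ has a subsequence along which
$$
(U,\partial_tU)(t_n)\to(\phi,0)\quad\text{in }H^1_\loc(\R^N)\times L^2_\loc(\R^N)
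$$
for some $\phi\in\mathcal S$.
\end{itemize}
\end{thm}

Inequality~\eqref{eq:tail} means that no breather decays faster than $|x|^{(1-N)/2}$ in the quadratic mean, which is the rate predicted in~\cite{MS}. Part~(ii) also excludes nonstationary quasiperiodic and almost periodic solutions in the energy space, since those return arbitrarily close to their initial data. As the set of limit points is connected, $U(t)$ converges to a single stationary solution whenever $\mathcal S$ is countable.

The proof combines ideas from two fields. From Komech and Komech~\cite{KK1} we take the principle that limit trajectories have their frequencies in $[-m,m]$, whereas a polynomial enlarges the range of frequencies. For a distributed nonlinearity the first statement is available only outside the medium and the second only inside. An edge connects the two regions. In linear scattering theory this effect was discovered by Bl{\aa}sten, P\"aiv\"arinta and Sylvester~\cite{BPS}. We also refer to~\cite{Bla} for sources, \cite{PSV} for generic angles and~\cite{EH} for an approach by expansions of Kondrat'ev type~\cite{Kon}. Nonradiating second harmonics are studied in~\cite{CHLV}. The use of analyticity in time for unique continuation follows~\cite{HaR,LL}. What is new is a scaling limit in complex time, which reduces the interaction of all harmonics to one stationary nonlinear problem in a sector, together with a Liouville theorem for that problem.

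\medskip

Section~\ref{sec:App} contains examples and the discussion of (A3). In Section~\ref{sec:Proof} we derive Theorem~\ref{thm:main} from Propositions~\ref{prop:gap}--\ref{prop:liouville}, which are proved in Section~\ref{sec:Aux}.

\section{Applications and Examples}\label{sec:App}

\subsection{The Cubic Klein--Gordon Equation}

Let $\Omega$ be a rectangle in $\R^2$, or a box, a finite circular cylinder or a half-ball in $\R^3$. For a cubic polynomial $F$ with $F(0)=0$, the nonlinearity $\one_\Omega F(U)$ satisfies (A1)--(A3) with $\theta=\frac\pi2$. For the cylinder and the half-ball of radius one we may take
$$
\Phi=\big((1-y_1)\cos z,(1-y_1)\sin z,y_2\big)
$$
and $\Phi=(1-y_1)(\cos y_2\cos z,\cos y_2\sin z,\sin y_2)$, respectively. So Theorem~\ref{thm:main} applies to these equations, whether focusing or defocusing.

The breathers of~\cite{MS} are only known to be distributional solutions. For $N=2$ and $p=4$, which is within the range of exponents treated there, they belong to $L^4_\loc(\T\times\R^2)$ with $\T=\R/2\pi\mathbb Z$. Our result extends to this class.

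\begin{cor}[Distributional Breathers]\label{cor:distr}
Let $N=2$, $p=4$ and $Q=\one_\Omega$ for a rectangle $\Omega$. Every distributional solution $U\in L^4_\loc(\T\times\R^2)$ of~\eqref{eq:MS} that is not constant in time satisfies~\eqref{eq:tail}.
\end{cor}

\begin{proof}
Suppose that~\eqref{eq:tail} fails. By Theorem~\ref{thm:main} it suffices to show that $U$ has locally finite energy. Each Fourier mode lies in $W^{2,4/3}_\loc\subset H^1_\loc$. So we only need to consider the sum $w$ of the modes $w_ke^{ikt}$ with $|k|>m$. By Rellich's lemma, recalled in the proof of Proposition~\ref{prop:gap}, $w$ has compact support. So does $h:=\partial_{tt}w-\Delta w\in L^{4/3}(\T\times\R^2)$. The resolvent estimate in~\cite[Lemma~1]{MS} gives
$$
\|w_k\|_6\le C|k|^{-2/3}\|h_k\|_{6/5}\le C|k|^{-2/3}\|h_k\|_{4/3}.
$$
The inequalities of Hausdorff--Young, Minkowski and H\"older now yield
$$
\|w\|_6\le C\Big(\sum_k\|w_k\|_6^{6/5}\Big)^{\frac56}
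\le C\Big(\sum_{k\ne0}|k|^{-\frac87}\Big)^{\frac7{12}}\Big(\sum_k\|h_k\|_{4/3}^4\Big)^{\frac14}\le C\|h\|_{4/3}.
$$
Hence $U\in L^6_\loc$ and $h\in L^2$. By Lemma~\ref{lem:energy} below, $w$ has bounded energy.
\end{proof}

\subsection{Radiation Damping for Large Data}

With $\Omega$ as above and $\mu\in\R$ we consider
\begin{equation}\label{eq:well}
\partial_{tt}U-\Delta U+m^2U=\one_\Omega(x)(\mu U-U^3).
\end{equation}

\begin{cor}[Potential Wells]\label{cor:well}
Every finite-energy solution of~\eqref{eq:well} is global and converges to $\mathcal S\times\{0\}$ in $H^1_\loc\times L^2_\loc$ as $t\to\infty$. If $-\Delta+m^2-\mu\one_\Omega\ge0$, it converges to zero in this space.
\end{cor}

\begin{proof}
The nonlinearity is locally Lipschitz from $H^1$ to $L^2$, and the conserved energy is at least $\frac12\int(U_t^2+|\nabla U|^2+m^2U^2)-\frac14\mu^2|\Omega|$. So solutions are global and bounded, and Theorem~\ref{thm:main}~(ii) applies. Under the additional assumption, testing the equation for $\phi\in\mathcal S$ with $\phi$ gives $\phi=0$ in $\Omega$. Then $(-\Delta+m^2)\phi=0$ in $\R^N$, so $\phi=0$.
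\end{proof}

For $0<\mu\le m^2$ and large $\Omega$, the operator $-\Delta+m^2-\mu\one_\Omega$ has arbitrarily many eigenvalues in $(0,m^2)$. Each of them gives a strongly localized breather of the linearized equation. By the corollary, all these oscillations die out in~\eqref{eq:well}, whatever their size and whatever resonances hold among their frequencies.

\subsection{Other Angles}

Let $\Theta_d$ be the set of $\theta\in(0,2\pi)\setminus\{\pi\}$ such that~\eqref{eq:angle} has a nontrivial solution for some $n\ge1$. With $\zeta:=e^{2i\theta}$, the binomial theorem turns~\eqref{eq:angle} into
\begin{equation}\label{eq:forms}
\begin{gathered}
A_n(a,b;\zeta)=A_n(b,a;\zeta^{-1})=0,\\
A_n(a,b;\zeta):=\sum_{j=0}^d\binom dj\frac{\zeta^{jn+1}-1}{jn+1}\,a^jb^{d-j}.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:angles}
The set $\Theta_d$ has no accumulation point in $(0,2\pi)\setminus\{\pi\}$, and $\cos\theta$ is algebraic for every $\theta\in\Theta_d$.
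\end{lem}

\begin{proof}
If $|a|\le|b|$, then $|A_n(a,b;\zeta)|\ge2|b|^d\big(|\sin\theta|-\frac{2^d-1}{n+1}\big)$. If $|b|\le|a|$, we argue likewise with the second equation. Thus a nontrivial solution requires $(n+1)|\sin\theta|<2^d$. For fixed $n$, the resultant of the binary forms $A_n(a,b;\zeta)$ and $\zeta^{dn+1}A_n(b,a;\zeta^{-1})$ is a polynomial in $\zeta$ with rational coefficients. At $\zeta=0$ the second form equals $b^d/(dn+1)$, and the first one equals $-a^d/(dn+1)$ when $b=0$. So the resultant does not vanish at $\zeta=0$. It therefore has finitely many zeros, all algebraic.
\end{proof}

The proof shows that (A3) is a finite condition for each given angle. Theorem~\ref{thm:main} covers every convex polygon or polyhedron $\Omega$ with one (dihedral) angle outside $\Theta_d$, with $f=\one_\Omega F(U)$ and $F$ of degree $d$.

\subsection{Scope of the Method}

\begin{itemize}
\item \textbf{(Small inclusions)} Let $f$ be any nonlinearity as in (A1) with $d\le3$, let $\Omega\subset\cD$ be a closed rectangle or box, and let $\eps\neq0$. Then $f+\eps\one_\Omega U^3$ satisfies (A1)--(A3). So one arbitrarily small and weak inclusion, placed anywhere in $\cD$, excludes all strongly localized breathers.
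\item \textbf{(Cases not covered)} We prove nothing for $Q\equiv1$, for smooth media such as a ball, for nonpolynomial nonlinearities, or for the angles violating (A3). The convergence in Theorem~\ref{thm:main}~(ii) is local, and we do not claim that the remainder is a free wave.
\end{itemize}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:Proof}

We first explain the mechanism for $N=2$ and $f=\one_SU^d$ near the corner. A solution that does not radiate has only frequencies in $[-m,m]$ outside the medium. Inside, the source $U(t,0)^d\one_S$ creates a singular term $U(t,0)^dh(x)\log|x|$, where $h\neq0$ is a harmonic quadratic polynomial. This term is visible from outside, so the frequencies of $U(t,0)$ are at most $m/d$ in modulus. Singular terms of higher order give further restrictions. However, $U$ may vanish to high order at the corner, and terms of different origin may cancel. We therefore treat all orders at once by letting $|\Imag t|\to\infty$, where the highest frequencies dominate.

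\medskip

We turn to the rigorous argument. The spectrum of a bounded function of $t$ is the support of its Fourier transform, and $*$ denotes convolution in $t$. We call a solution $U$ on $\R$ \emph{nonradiating} if
\begin{equation}\label{eq:nonrad}
\chi*U=0\quad\text{on }\R\times\cD\qquad\text{whenever }\hat\chi\in C_c^\infty(\R\setminus[-m,m]).
\end{equation}
All proofs of the following propositions are given in Section~\ref{sec:Aux}.

\begin{prop}\label{prop:gap}
Assume (A1).
\begin{itemize}
\item[(i)] A periodic solution that violates~\eqref{eq:tail} is nonradiating.
\item[(ii)] If $U$ is as in Theorem~\ref{thm:main}~(ii) and $t_n\to\infty$, then there is a nonradiating solution $V\in L^\infty(\R;H^1(\R^N))$ such that, along a subsequence, $(U,\partial_tU)(t_n)\to(V,\partial_tV)(0)$ in $H^1_\loc\times L^2_\loc$.
\end{itemize}
\end{prop}

\begin{prop}\label{prop:analytic}
Assume (A1), let $U$ be nonradiating and let $B$ be a ball. Then $t\mapsto U(t)$ extends to a bounded holomorphic map from a strip $\{|\Imag t|<\sigma\}$ to $H^2(B)$.
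\end{prop}

Next we study $u(t,y,z):=U(t,\Phi(y,z))$ near $y=0$. We restrict $z$ to a small interval $I$ about $0$ such that $\tilde q_d(0,z)\ne0$ on $\overline I$. The equation becomes
\begin{equation}\label{eq:local}
-\Delta_yu=\cP u+\one_S(y)\sum_{j=1}^d\tilde q_ju^j,\qquad\cP:=(\Delta_x-\Delta_y)-\partial_{tt}-m^2.
\end{equation}
The operator $\cP$ has order two and smooth coefficients that do not depend on $t$. Since $\Phi'(0,z)$ is orthogonal, the coefficients of the second derivatives in $y$ vanish at $y=0$.

Let $(r,\varphi)$ be polar coordinates for $y$. We write $\cE_n$ for the space of finite sums $\sum_{l\geq 0} r^n\phi_l(\varphi)(\log r)^l$, where the $\phi_l$ are complex-valued, $2\pi$-periodic and smooth on $(0,\theta)$ and on $(\theta,2\pi)$ up to the endpoints. Its elements are said to have degree $n$. The subspace $\cE_n^1$ is defined by $\phi_l\in C^1(\R)$. We write $v^\ext$ for the restriction of $v$ to $\R^2\setminus\overline S$. Finally, $\cA$ is the algebra of smooth functions of $(t,z)\in\R\times I$ all of whose derivatives are bounded. The algebraic tensor product $\cA\otimes\cE_n$ consists of the finite sums $\sum_ia_i(t,z)v_i(y)$ with $a_i\in\cA$ and $v_i\in\cE_n$.

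\begin{prop}\label{prop:expansion}
Assume (A1), (A2) and let $U$ be nonradiating. There are $u_n\in\cA\otimes\cE_n^1$, $n\ge0$, with the following properties.
\begin{itemize}
\item[(i)] For every $M$ and every derivative $\partial$ with respect to $(t,z)$ we have $\partial(u-u_0-\dots-u_M)=O(r^{M+1/2})$ as $r\to0$, uniformly in $(t,z)$.
\item[(ii)] For $y\neq 0$ we have $-\Delta_yu_n=g_{n-2}$. Here $g_{-2}=g_{-1}=0$, and $g_k$ is the sum of all terms of degree $k$ that arise when $\sum u_n$ and the Taylor series in $y$ of the coefficients are inserted into the right hand side of~\eqref{eq:local}.
\end{itemize}
\end{prop}

For a sequence $W=(W_n)_{n\ge0}$ we abbreviate $[W^d]_k:=\sum_{n_1+\dots+n_d=k}W_{n_1}\cdots W_{n_d}$, which is zero for $k<0$. Given $\gamma\in\R\setminus\{0\}$, we call $W$ a \emph{formal solution} if $W_n\in\cE_n^1$ and
\begin{equation}\label{eq:formal}
-\Delta W_n=\gamma\one_S[W^d]_{n-2}\quad\text{in }\R^2\setminus\{0\}\quad\text{for all }n\ge0.
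\end{equation}
We say that it has \emph{finite exterior} if $W_n^\ext\neq0$ for at least one and at most finitely many $n$. The next two results are the core of the paper.

\begin{prop}\label{prop:limit}
If one of the $u_n$ from Proposition~\ref{prop:expansion} depends on $t$, then there is a formal solution with finite exterior for some $\gamma\neq0$.
\end{prop}

\begin{prop}\label{prop:liouville}
Assume (A3). Then no formal solution has finite exterior.
\end{prop}

\noindent\textbf{Proof of Theorem~\ref{thm:main}.}
By Proposition~\ref{prop:gap} it suffices to show that every nonradiating solution $U$ is stationary. By Propositions~\ref{prop:limit} and~\ref{prop:liouville}, none of the $u_n$ depends on $t$. With $x_0:=\Phi(0,0)$, Proposition~\ref{prop:expansion}~(i) therefore gives
$$
\sup_{t\in\R}|\partial_tU(t,x)|\le C_M|x-x_0|^M\quad\text{for all }M\text{ and all }x\text{ near }x_0.
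$$
Let $B$ be any ball containing $x_0$, and recall that $H^2(B)\subset C(\overline B)$. By Proposition~\ref{prop:analytic} and the three lines theorem, these bounds extend to a strip $\{|\Imag t|<\sigma\}$, after decreasing $\sigma$. Fix $t_0\in\R$ and put $w(s,x):=\partial_tU(t_0+is,x)$. Then $w\in H^2((-\sigma,\sigma)\times B)$ solves the elliptic equation
$$
\partial_{ss}w+\Delta w=\big(m^2-\partial_Uf(x,U(t_0+is,x))\big)w.
$$
The potential is bounded, and $w$ vanishes to infinite order at $(0,x_0)$. The strong unique continuation theorem for the inequality $|\Delta_{s,x}w|\le C|w|$, see~\cite{JK}, gives $w=0$. Since $t_0$ and $B$ were arbitrary, $\partial_tU=0$. \hfill$\square$

\section{Proofs of auxiliary results}\label{sec:Aux}

We fix $R_0$ such that $B_{R_0}$ contains the supports of all $q_j$. We write $\Box:=\partial_{tt}-\Delta$ and $\|h\|_*:=\sup_t\int_t^{t+1}\|h(s)\|_2\dd s$.

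Every solution $U$ is bounded in $L^{d-1}(J;L^{6(d-1)}(B_{R_0}))$, uniformly for time intervals $J$ of length one. For $N=2$ this is Sobolev's inequality. For $N=3$ and a cutoff $\eta\in C_c^\infty(\R^3)$ we have $\Box(\eta U)\in L^\infty L^2$, so it follows from the $L^4_tL^{12}_x$ Strichartz estimate~\cite{KT}. By H\"older's inequality, any two solutions satisfy
\begin{equation}\label{eq:lip}
\|f(\cdot,U)-f(\cdot,V)\|_{L^1(J;L^2)}\le C\sup_{t\in J}\|U(t)-V(t)\|_{L^3(B_{R_0})},
\end{equation}
where $C$ depends only on their local energy bounds. We also need the following standard observability estimate.

\begin{lem}\label{lem:energy}
Let $w$ be supported in $\R\times\overline{B_R}$ and assume $\|w\|_*+\|\Box w\|_*<\infty$. Then
$$
\sup_t\big(\|\partial_tw(t)\|_2+\|w(t)\|_{H^1}\big)\le C_R\|\Box w\|_*.
$$
\end{lem}

\begin{proof}
After mollifying and enlarging $R$, we may assume that $w$ is smooth with bounded derivatives. Put $h:=\Box w$, $e(t)^2:=\int(w_t^2+|\nabla w|^2)$, $\bar e:=\sup e$ and $\Lambda w:=x\cdot\nabla w+\frac{N-1}2w$. Then $\|\Lambda w\|_2\le C_Re$ and
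$$
|e'|\le\|h\|_2,\qquad\frac{\mathrm d}{\mathrm dt}\int w_t\Lambda w=-\frac12e^2+\int h\Lambda w.
$$
Integrating over $[t,t+T]$ with $T\ge1$, we obtain
$$
Te(t)^2\le2\int_t^{t+T}e^2+8T^3\|h\|_*^2\le C_R\big(\bar e^2+T\bar e\|h\|_*\big)+8T^3\|h\|_*^2.
$$
The claim follows by taking the supremum over $t$ and choosing $T$ large.
\end{proof}

\subsection*{Proof of Proposition~\ref{prop:gap}}~

\step{1}{Reduction to large $|x|$ and proof of (i).}
It suffices to verify~\eqref{eq:nonrad} for $|x|>R_0$. Indeed, $v:=\chi*U$ is entire in $t$, and $(s,x)\mapsto v(t+is,x)$ solves $\Delta_{s,x}v=m^2v$ in the connected set $\R\times\cD$. So this function is real analytic there.

If $U$ is periodic, then a Fourier mode with frequency $|\tau|>m$ solves $\Delta v+(\tau^2-m^2)v=0$ for $|x|>R_0$. By Rellich's lemma, such a function vanishes for $|x|>R_0$ if $\liminf_{R\to\infty}R^{-1}\int_{R_0<|x|<R}|v|^2=0$. This proves~(i).

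\step{2}{Construction of $V$.}
The functions $U_n:=U(t_n+\cdot)$, $\partial_tU_n$ and $\partial_{tt}U_n$ are bounded in $H^1$, $L^2$ and $H^{-1}$, respectively. By the Arzel\`a--Ascoli theorem, a subsequence satisfies $(U_n,\partial_tU_n)\to(V,\partial_tV)$ in $L^3_\loc\times H^{-1}_\loc$, locally uniformly in $t$. By~\eqref{eq:lip} we have $f(\cdot,U_n)\to f(\cdot,V)$ in $L^1_\loc(\R;L^2)$. So $V$ is a solution, and it is bounded in the energy space.

Let $K(t)$ be the free Klein--Gordon group on $H^1\times L^2$, and recall that each of its orbits tends to zero in $H^1_\loc\times L^2_\loc$. Let $\Pi$ be a smooth Fourier multiplier in $x$ that equals $0$ for $|\xi|\le1$ and $1$ for $|\xi|\ge2$. The group velocity is bounded from below on its support. Integration by parts in the kernel therefore gives, for every ball $B$ and every $g$ supported in $B_{R_0}$,
$$
\|\Pi K(s)(0,g)\|_{H^1(B)\times L^2(B)}\le C(1+s)^{-2}\|g\|_2\qquad(s\ge0).
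$$
Consequently,
$$
\Pi(U,\partial_tU)(t_n)=K(t_n)\Pi(U,\partial_tU)(0)+\int_0^{t_n}\Pi K(s)\big(0,f(\cdot,U_n(-s))\big)\dd s
$$
converges in $H^1_\loc\times L^2_\loc$. The sequence $(1-\Pi)(U,\partial_tU)(t_n)$ is precompact in this space. This gives the asserted convergence.

\step{3}{$V$ is nonradiating.}
Let $\tilde U$ be the difference between $U$ and the free solution with the same initial data, extended by zero to $t<0$. Then $\tilde U(t_n+\cdot)\to V$ in $L^2_\loc$ as well. For a spherical harmonic $Y$ and $r=|x|>R_0$, the function $\psi(t,r):=r^{(N-1)/2}\int_{|\omega|=1}\tilde U(t,r\omega)Y(\omega)\dd\omega$ solves
$$
\psi_{tt}-\psi_{rr}+(m^2+c_Yr^{-2})\psi=0\qquad(t\in\R).
$$
Moreover, $\psi,\psi_t,\psi_r$ are bounded in $L^2(R_0,\infty)$ uniformly in $t$. Choose $\eta\in C_c^\infty(\R)$ equal to one near $0$. For $T\geq1$, let $P_T(\tau,r)$ be the Fourier transform in $t$ of $\eta(t/T)\psi$. Then
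$$
\partial_{rr}P_T+(\tau^2-m^2-c_Yr^{-2})P_T=e_T,
$$
and Plancherel's theorem gives, in $L^2(\dd\tau\dd r)$,
$$
\|e_T\|\le CT^{-1/2},\qquad\|P_T\|+\|\partial_rP_T\|\le CT^{1/2}.
$$
Fix $r_0>R_0$ and a compact set $\Sigma\subset\R\setminus[-m,m]$. Since $r^{-2}$ is integrable at infinity, Gronwall's inequality yields
$$
|P_T(\tau,r_0)|\le C\Big(|P_T(\tau,r)|+|\partial_rP_T(\tau,r)|+\int_{r_0}^r|e_T(\tau,r')|\dd r'\Big)
$$
for all $\tau\in\Sigma$ and $r\ge r_0$. We take the norm in $L^2(\Sigma)$ and average over $r\in[r_0,r_0+T]$. This gives $\|P_T(\cdot,r_0)\|_{L^2(\Sigma)}\le C$ uniformly in $T$. So the Fourier transform of $\psi(\cdot,r_0)$ belongs to $L^2_\loc(\R\setminus[-m,m])$. For $\chi$ as in~\eqref{eq:nonrad}, the Riemann--Lebesgue lemma shows that $(\chi*\psi)(t,r_0)\to0$ as $t\to\infty$. Hence every spherical harmonic component of $\chi*V$ vanishes for $|x|>R_0$. \hfill$\square$

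\subsection*{Proof of Proposition~\ref{prop:analytic}}~

We may assume that $B=B_R$ with $R>R_0$. Choose a real Schwartz function $\kappa$ such that $\hat\kappa\in C_c^\infty(\R)$ equals one near $[-m,m]$, and put $\cH v:=v-\kappa*v$. Let $v$ be a time derivative or a difference quotient in time of $U$, and let $g$ be obtained from $f(\cdot,U)$ by the same operation. By~\eqref{eq:nonrad},
\begin{equation}\label{eq:high}
\cH v=0\quad\text{for }|x|\geq R_0,\qquad\Box\cH v=\cH(g-m^2v).
\end{equation}

\step{1}{A first gain of regularity.}
Take $v=(U(\cdot+h)-U)/h$. Then $v$ is bounded in $L^\infty L^2(B)$ uniformly in $h$, and $\kappa*v$, $\partial_t\kappa*v$ are bounded in $L^\infty H^1(B)$ uniformly in $h$. Lemma~\ref{lem:energy}, \eqref{eq:high} and~\eqref{eq:lip} give
\begin{align*}
\sup_t\big(\|\partial_tv\|_{L^2(B)}+\|v\|_{H^1(B)}\big)&\le C+C\sup_t\|v\|_{L^3(B)}\\
&\le C'+\tfrac12\sup_t\|v\|_{H^1(B)}.
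\end{align*}
Letting $h\to0$, we find $\partial_tU\in L^\infty H^1(B)$ and $\partial_{tt}U\in L^\infty L^2(B)$. Since $R$ is arbitrary, elliptic regularity shows that $U$ belongs to the space $X$ with norm
$$
\|v\|_X:=\sup_t\big(\|v\|_{H^2(B)}+\|\partial_tv\|_{H^1(B)}+\|\partial_{tt}v\|_{L^2(B)}\big).
$$
Because $N\le3$, this space is an algebra.

\step{2}{Majorants.}
Suppose that $U,\dots,\partial_t^kU\in X$ and take $v=\partial_t^kU$. Clearly $\|\partial_t\kappa*v\|_X\le C\|v\|_X$. We apply Lemma~\ref{lem:energy} to $\partial_{tt}\cH v$. This bounds $\partial_t^3\cH v$ in $L^2$ and $\partial_{tt}\cH v$ in $H^1$. Then~\eqref{eq:high} bounds $\Delta\partial_t\cH v$ in $L^2$, and hence the compactly supported function $\partial_t\cH v$ in $H^2$. Altogether,
\begin{align*}
\|\partial_t^{k+1}U\|_X&\le C\Big(\|v\|_X+\sup_t\big(\|\partial_tg\|_2+\|\partial_{tt}g\|_2\big)\Big)\\
&\le C\sum_{j=1}^d\|\partial_t^k(U^j)\|_X,
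\end{align*}
with $C$ independent of $k$. By the Leibniz rule, the numbers $a_k:=\|\partial_t^kU\|_X/k!$ satisfy
$$
(k+1)a_{k+1}\le C\sum_{j=1}^d\ \sum_{k_1+\dots+k_j=k}a_{k_1}\cdots a_{k_j}.
$$
So they are dominated by the Taylor coefficients of the analytic solution of $A'=C(A+\dots+A^d)$, $A(0)=a_0$. Thus $a_k\le C_1^{k+1}$ for some $C_1$, which proves the claim. \hfill$\square$

\subsection*{Proof of Proposition~\ref{prop:expansion}}~

For $k\in\{0,2\}$ and $\mu>0$ we write $v\in O_k(\mu)$ if there is $\rho>0$ such that
$$
\sup_{(t,z)\in\R\times I}\ \sup_{0<r\le\rho}\ r^{|\alpha|-\mu-\frac12}\,\|\partial\partial_y^\alpha v(t,\cdot,z)\|_{L^4(|y|<r)}<\infty
$$
for all $|\alpha|\le k$ and all derivatives $\partial$ in $(t,z)$. By Sobolev's inequality, $v\in O_2(\mu)$ implies $\partial v=O(r^\mu)$.

\step{1}{Regularity along the edge.}
By Proposition~\ref{prop:analytic}, each $\partial_t^aU$ is bounded locally in $x$ and uniformly in $t$. By the equation, so is $\Delta\partial_t^aU$. Hence $\partial_t^au\in L^\infty_tW^{2,4}_\loc$. The only nonsmooth coefficient in~\eqref{eq:local} is $\one_S(y)$, which does not depend on $z$. Difference quotients in $z$ and interior $W^{2,4}$ estimates for $\Delta_x$ therefore give $\partial_t^a\partial_z^bu\in L^\infty_tW^{2,4}_\loc$ for all $a$, by induction on $b$. By Sobolev's inequality in $z$, all $\partial u(t,\cdot,z)$ are bounded in $W^{2,4}$ on a fixed disc. Let $u_0+u_1$ be the first order Taylor polynomial of $u$ at $y=0$. Then Morrey's inequality shows $u-u_0-u_1\in O_2(\frac32)$.

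\step{2}{Two facts about the Laplacian in $\R^2$.}
(a) For $n\ge2$, the map $\Delta:\cE_n^1\to\cE_{n-2}$ is onto. To see this, put $L:=\log r$ and note that
\begin{equation}\label{eq:laplace}
\Delta(r^n\phi L^l)=r^{n-2}\big((\phi''+n^2\phi)L^l+2nl\,\phi L^{l-1}+l(l-1)\phi L^{l-2}\big).
\end{equation}
Given $\psi$, write $\psi=\psi_0+\phi''+n^2\phi$ with $\psi_0$ in the span of $e^{\pm in\varphi}$. Then the Laplacian of $r^n\big(\phi L^l+\frac{1}{2n(l+1)}\psi_0L^{l+1}\big)$ equals $r^{n-2}\psi L^l$ up to lower powers of $L$. The claim follows by induction on $l$.

(b) Let $\mu>2$ not be an integer, and let $v\in W^{2,4}(B_\rho)$ satisfy $\|\Delta v\|_{L^4(B_r)}\le Ar^{\mu-3/2}$ for $r\le\rho$. Then there is a harmonic polynomial $h$ of degree less than $\mu$, depending linearly on $v$, such that the coefficients of $h$ and the quantities
$$
r^{|\alpha|-\mu-\frac12}\|\partial^\alpha(v-h)\|_{L^4(B_r)}\qquad(|\alpha|\le2,\ r\le\rho/4)
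$$
are bounded by $C(A+\|v\|_{L^4})$. This is classical~\cite{CZ}. With the fundamental solution $\Gamma$ of $\Delta$, put
$$
\tilde v(y):=\int_{B_\rho}\Big(\Gamma(y-y')-\sum_{|\beta|<\mu}\partial^\beta\Gamma(-y')\frac{y^\beta}{\beta!}\Big)\Delta v(y')\dd y'.
$$
Summation over dyadic annuli gives $|\tilde v(y)|\le CA|y|^\mu$. The function $v-\tilde v$ is harmonic, and we let $h$ be its Taylor polynomial. Interior $W^{2,4}$ estimates give the bounds for the derivatives.

\step{3}{Induction.}
Let $M\ge1$ and suppose that $u_0,\dots,u_M$ satisfy (ii) and that $R_M:=u-\sum_{n\le M}u_n\in O_2(M+\frac12)$. The operator $\cP$ lowers the degree by at most one and maps $O_2(M+\frac12)$ into $O_0(M-\frac12)$. No terms of negative degree occur, since $u_0$ and $u_1$ are polynomials in $y$. Hence $g_0,\dots,g_{M-1}$ involve only $u_0,\dots,u_M$, they satisfy $g_k\in\cA\otimes\cE_k$, and the right hand side of~\eqref{eq:local} equals $\sum_{k\le M-1}g_k$ modulo $O_0(M-\frac12)$.

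By (a) there is $\tilde u\in\cA\otimes\cE^1_{M+1}$ with $-\Delta_y\tilde u=g_{M-1}$. It lies in $W^{2,4}$ near $y=0$, and $\Delta_y(R_M-\tilde u)\in O_0(M-\frac12)$. We apply (b) with $\mu=M+\frac32$ to $R_M-\tilde u$ and to its derivatives in $(t,z)$. This yields a harmonic polynomial $h$ with coefficients in $\cA$ such that $R_M-\tilde u-h\in O_2(M+\frac32)$. Since $R_M-\tilde u=O(r^{M+1/2})$, the polynomial $h$ is homogeneous of degree $M+1$. So $u_{M+1}:=\tilde u+h$ completes the induction. \hfill$\square$

\subsection*{Proof of Proposition~\ref{prop:limit}}~

For $v\in\cA\otimes\cE_n$, or for its restriction $v^\ext$, let $\type(v)\in[0,\infty]$ be the least $\tau$ such that the spectrum of $v(\cdot,y,z)$ lies in $[-\tau,\tau]$ for all $y,z$. The type is not increased by differentiation or by multiplication with functions of $(y,z)$, and $\type(vw)\le\type(v)+\type(w)$. Functions of type zero do not depend on $t$, because they are bounded.

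Each such $v$ takes its values in a finite-dimensional space of functions of $y$, on which we fix a norm $|\cdot|$. If $\tau=\type(v)$ is finite, then $v$ is entire in $t$. By the Paley--Wiener and Phragm\'en--Lindel\"of theorems,
\begin{equation}\label{eq:PW}
|v(t,z)|\le Ce^{\tau|\Imag t|}\qquad(t\in\C,\ z\in I),
\end{equation}
and no smaller nonnegative exponent is possible.

\step{1}{The types of the $u_n$.}
Let $\chi$ be as in~\eqref{eq:nonrad}. Proposition~\ref{prop:expansion}~(i) gives $\sum_{n\le M}\chi*u_n^\ext=O(r^{M+1/2})$ for all $M$. Hence $\chi*u_n^\ext=0$, that is, $\type(u_n^\ext)\le m$ for all $n$. We put
$$
\nu:=\frac2{d-1},\qquad c:=\sup_{n\geq0}\frac{\type(u_n^\ext)}{n+\nu}<\infty.
$$
The choice of $\nu$ ensures that
\begin{equation}\label{eq:weights}
n_1+\dots+n_d=n-2\quad\Longrightarrow\quad\sum_{i=1}^d(n_i+\nu)=n+\nu.
\end{equation}
The map $v\mapsto(\Delta v,v^\ext)$ is injective on $\cE_n^1$, because a harmonic function on $\R^2\setminus\{0\}$ that vanishes outside $S$ is zero. Consequently,
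\begin{equation}\label{eq:recover}
u_n=\mathcal L_n(g_{n-2},u_n^\ext)
\end{equation}
for a linear map $\mathcal L_n$ between finite-dimensional spaces that does not depend on $(t,z)$.

We claim that $\type(u_n)\le c(n+\nu)$ for all $n$. For $n\le 1$ this follows from~\eqref{eq:recover}. Let $n\ge2$ and assume the claim for smaller indices. Up to smooth factors depending on $z$, the function $g_{n-2}$ is a finite sum of terms of two kinds. Those coming from $\cP$ are derivatives of some $u_k$ with $k\le n-1$, multiplied by monomials in $y$. Their type is at most $c(n+\nu-1)$. The others are of the form
$$
\one_Sy^\beta u_{n_1}\cdots u_{n_j},\qquad j\le d,\quad|\beta|+n_1+\dots+n_j=n-2,
$$
and their type is at most $c\,(n+\nu-|\beta|-(d-j)\nu)$. Separating the terms with $j=d$ and $\beta=0$, we find
\begin{equation}\label{eq:split}
\begin{gathered}
g_{n-2}=\tilde q_d(0,z)\one_S[u^d]_{n-2}+\tilde g_{n-2},\\
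\type(\tilde g_{n-2})\le c\,(n+\nu-\min\{1,\nu\}),
\end{gathered}
\end{equation}
and $\type([u^d]_{n-2})\le c(n+\nu)$. Now~\eqref{eq:recover} proves the claim. Since some $u_n$ depends on $t$, it follows that $c>0$.

\step{2}{The scaling limit.}
Because $\type(u_n^\ext)\le m$ and $c>0$, the set
$$
\mathcal J:=\{n:\type(u_n^\ext)=c(n+\nu)\}
$$
is finite and nonempty. Define
$$
\lambda(t,z):=\max_{n\in\mathcal J}|u_n^\ext(t,z)|^{1/(n+\nu)}\qquad(t\in\C,\ z\in I).
$$
By~\eqref{eq:PW} and the optimality of the exponent, there are points $(t_k,z_k)$ with $\sigma_k:=|\Imag t_k|\to\infty$ and $\lambda_k:=\lambda(t_k,z_k)=e^{(c+o(1))\sigma_k}$. We may assume that $z_k\to z_*\in\overline I$. We put
$$
W_n^k:=\lambda_k^{-(n+\nu)}u_n(t_k,\cdot,z_k)\in\cE_n^1.
$$
By construction, $\max_{n\in\mathcal J}|(W_n^k)^\ext|=1$. For $n\notin\mathcal J$, \eqref{eq:PW} gives $(W_n^k)^\ext\to0$ as $k\to\infty$. The identities $-\Delta_yu_n=g_{n-2}$, \eqref{eq:recover} and~\eqref{eq:split} extend to complex $t$. Together with~\eqref{eq:PW} and~\eqref{eq:weights} they show that, for each fixed $n$,
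$$
-\Delta W_n^k=\tilde q_d(0,z_k)\one_S[(W^k)^d]_{n-2}+o(1)\qquad(k\to\infty).
$$
By~\eqref{eq:recover} and induction on $n$, each sequence $(W_n^k)_k$ is bounded in a finite-dimensional space. A diagonal subsequence converges to a formal solution $W$ with $\gamma=\tilde q_d(0,z_*)\neq0$. We have $W_n^\ext=0$ for $n\notin\mathcal J$ and $\max_{n\in\mathcal J}|W_n^\ext|=1$. So $W$ has finite exterior. \hfill$\square$

\subsection*{Proof of Proposition~\ref{prop:liouville}}~

Suppose that $W$ is a formal solution with finite exterior, and let $\nu$ be as above.

\step{1}{Removal of the logarithms.}
Write $W_n=\sum_lW_{n,l}(\log r)^l$ with homogeneous $W_{n,l}$. Let $\varrho$ be the maximum of $l/(n+\nu)$ over the finitely many pairs with $W_{n,l}^\ext\neq0$. We show by induction on $n$ that $W_{n,l}=0$ for $l>\varrho(n+\nu)$. By~\eqref{eq:weights} and the induction hypothesis, the right hand side of~\eqref{eq:formal} contains no power of $\log r$ above $\varrho(n+\nu)$. Suppose that the highest power $l$ in $W_n$ exceeded this number. Then $W_{n,l}$ would be harmonic in $\R^2\setminus\{0\}$ by~\eqref{eq:laplace}, and zero outside $S$ by the choice of $\varrho$. So it would vanish, which is a contradiction.

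Now put $\tilde W_n:=W_{n,\varrho(n+\nu)}$ if $\varrho(n+\nu)$ is an integer, and $\tilde W_n:=0$ otherwise. Comparing the coefficients of $(\log r)^{\varrho(n+\nu)}$ in~\eqref{eq:formal} and using~\eqref{eq:weights}, we see that $\tilde W$ is a formal solution. It has finite exterior by the choice of $\varrho$. We may thus assume that $W_n=r^n\phi_n(\varphi)$ for all $n$.

\step{2}{The lowest term.}
Equation~\eqref{eq:formal} now reads $-(\phi_n''+n^2\phi_n)=\gamma\one_{(0,\theta)}[W^d]_{n-2}|_{r=1}$ on the circle. Testing with $e^{\pm in\varphi}$ gives
\begin{equation}\label{eq:moments}
\int_0^\theta[W^d]_{n-2}\big|_{r=1}\,e^{\pm in\varphi}\dd\varphi=0\qquad\text{for all }n\ge2.
\end{equation}
Let $n$ be the least index with $W_n\ne0$. Then $\phi_n''+n^2\phi_n=0$ and $[W^d]_{dn}=W_n^d$. If $n=0$, then $W_0$ is a nonzero constant, and~\eqref{eq:moments} gives $\int_0^\theta e^{2i\varphi}\dd\varphi=0$. This is impossible because $\theta\ne\pi$. Hence $n\ge1$ and $\phi_n=ae^{in\varphi}+be^{-in\varphi}$, and by~\eqref{eq:moments} the pair $(a,b)\neq0$ solves~\eqref{eq:angle}. This finishes the proof unless $d=3$ and $\theta=\frac\pi2$, which we assume from now on.

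\step{3}{The right angle: identification of the lowest term.}
Here $\zeta=-1$, so the system~\eqref{eq:forms} is symmetric in $a$ and $b$. To determine $n$ we may therefore assume $|a|\le|b|$. Put $\xi:=a/b$. For even $n$, the first equation reads
$$
\sum_{j=0}^3c_j\xi^j=0,\qquad(c_0,c_1,c_2,c_3)=\Big(1,\frac3{n+1},\frac3{2n+1},\frac1{3n+1}\Big).
$$
Multiplying by $1-\xi$ and setting $c_4:=0$, we get $1=\sum_{j=1}^4(c_{j-1}-c_j)\xi^j$. The coefficients on the right are nonnegative with sum one, and the last two are positive. Since $|\xi|\le1$, this forces $\xi^3=\xi^4=1$. But $\xi=1$ is not a root. For odd $n$, the equation reads $1+\frac3{2n+1}\xi^2=0$, which forces $n=1$ and $a^2+b^2=0$. We conclude that
$$
W_0=0,\qquad W_1=\alpha\ell,\qquad\ell(y):=y_1+\eps y_2,
$$
for some $\alpha\in\C\setminus\{0\}$ and $\eps\in\{1,-1\}$.

\step{4}{The right angle: an explicit formal solution.}
Let $G$ be the power series solution of
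$$
-2G''=\gamma G^3,\qquad G(0)=0,\quad G'(0)=\alpha.
$$
Comparing degrees shows that $G$ is not a polynomial. By uniqueness, $G(is)=iG(s)$. In particular $G$ is odd and $G'(is)=G'(s)$. Near the origin we define
$$
W^*(y):=\begin{cases}G(\ell(y))&\text{for }y\in\overline S,\\[1mm]
\frac{1-\eps i}2\,G(y_1+iy_2)+\frac{1+\eps i}2\,G(y_1-iy_2)&\text{for }y\notin\overline S.\end{cases}
$$
On $\{y_2=0\}$ both expressions equal $G(y_1)$ and have $y_2$-derivative $\eps G'(y_1)$. On $\{y_1=0\}$ both equal $\eps G(y_2)$ and have $y_1$-derivative $G'(y_2)$. The first one solves $-\Delta W^*=\gamma(W^*)^3$ and the second one is harmonic. So the homogeneous parts $W_n^*$ constitute a formal solution without logarithms, with $W_0^*=0$ and $W_1^*=\alpha\ell$. Since $G$ is not a polynomial, $(W_n^*)^\ext\ne0$ for infinitely many $n$. In particular $W\neq W^*$.

\step{5}{The right angle: uniqueness.}
Let $j\ge2$ be the least index such that $Z:=W_j-W_j^*\neq0$. By~\eqref{eq:formal}, $Z$ is harmonic, so $Z=r^j(a'e^{ij\varphi}+b'e^{-ij\varphi})$. Moreover,
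$$
[W^3]_{j+2}-[(W^*)^3]_{j+2}=3\alpha^2\ell^2Z.
$$
Both $W$ and $W^*$ satisfy~\eqref{eq:moments} with $n=j+4$. With
$$
I_k:=\int_0^{\pi/2}(1+\eps\sin2\varphi)\,e^{2ik\varphi}\dd\varphi,
$$
the difference of these identities gives
$$
a'I_{j+2}+b'I_2=0,\qquad a'\,\overline{I_2}+b'\,\overline{I_{j+2}}=0.
$$
For $k\ge2$ one computes $|I_k|=1/k$ if $k$ is odd and $|I_k|=1/(k^2-1)$ if $k$ is even. Hence $|I_{j+2}|\le\frac15<\frac13=|I_2|$, and the determinant $|I_{j+2}|^2-|I_2|^2$ is nonzero. So $Z=0$. This contradiction completes the proof. \hfill$\square$

\end{document}
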